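\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\Sm}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
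\numberwithin{equation}{section}

\title[Weak reverse H\"older inequalities for Green functions]
{Weak reverse H\"older inequalities for Green functions\\ of arbitrary domains in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0<p<2$, let $a_d(p)$ be the critical value of $a$ above which $u^{a-p}|\nabla u|^p$ satisfies a weak reverse H\"older bound for every non-negative subharmonic function $u$ in $\R^d$. This exponent controls the negative moments of the Poisson kernel in an arbitrary domain. Caccioppoli's inequality gives $a_d(p)\leq p/2$. We improve on this for every $p$, uniformly in the dimension. In particular $u^{0.31}$ always lies in $W^{1,1}_{\rm loc}$, whereas $u^{0.23}$ is known not to in general. We also show that $a_d(p)\approx p^{d/(d-1)}$, which extends a theorem of Jones and Makarov to all dimensions. In the plane we obtain $a_2(p)<p^2/4$ with no connectivity assumption, so that both of Littlewood's exponents are smaller than the conjectured value $1/4$. The main tool is a monotonicity formula for the maximum of $u$ over balls.
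\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

A reverse H\"older inequality for harmonic measure says that the Poisson kernel does not stray far from its averages. Bennewitz and Lewis \cite{BL} proved a weak inequality of this kind for harmonic measures that need not be doubling, and Prats \cite{Prats} has extended their criterion to any doubling reference measure on a closed set. To apply such a criterion one needs geometric information, and for Ahlfors regular boundaries the exact requirement is known \cite{AHMMT}.

This paper is about what remains when nothing is assumed, either on the domain or on its harmonic measure. The boundary then carries no reference measure, but the level sets of the Green function do. One can therefore ask how fast the moments of the Poisson kernel may grow as these level sets approach the boundary. The question is local, and it makes sense for every non-negative subharmonic function.

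\begin{definition}
Let $d\geq2$, $0<p<2$ and $a>0$. The pair $(p,a)$ is \emph{admissible} in $\R^d$ if there is a constant $C$ such that
\begin{equation}\label{eqMain}
\left(\fint_B\left(\frac{r(B)\,|\nabla u|}{u}\right)^p u^a\,dx\right)^{\frac1a}\leq C\fint_{2B}u\,dx
\end{equation}
for every ball $B$ and every subharmonic $u\geq0$ in $2B$. The integrand is taken to be zero where $u=0$. We write $a_d(p)$ for the infimum of those $a$ for which $(p,a)$ is admissible.
\end{definition}

Suppose that $u$ is the Green function of a domain, extended by zero, with pole outside $2B$. The harmonic measure of $\{u>s\}$ is $d\omega_s=k\,d\HH^{d-1}$, with Poisson kernel $k=|\nabla u|$. By the coarea formula,
\begin{equation}\label{eqCoarea}
\int_Bu^{a-p}|\nabla u|^p\,dx=\int_0^\infty s^{b-1}\int_Bk^{-t}\,d\omega_s\,ds,
\qquad t:=2-p,\quad b:=1+a-p .
\end{equation}
So \eqref{eqMain} says that $\int_Bk^{-t}\,d\omega_s=O(s^{-b})$ on average in $s$. When $p=1$ this integral is the area of the level set. Elementary arguments give
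$$(p-1)_+\leq a_d(p)\leq p/2 .$$

For simply connected planar domains, the growth exponent in \eqref{eqCoarea} is the integral means spectrum of the Riemann map. The first gain over $1/2$ at $p=1$ is due to Clunie and Pommerenke \cite{CP}. Hedenmalm and Shimorin \cite{HS} reached $0.46$, and Beliaev and Smirnov \cite{BS2} constructed domains with exponent larger than $0.23$. Carleson and Jones \cite{CJ} conjectured the value $1/4$, and Kraetzer's conjecture \cite{Kr} predicts $p^2/4$ for all $0<p<2$. Jones and Makarov \cite{JM} showed that $p^2$ is the right order as $p\to0$.

For $d\geq3$ we know of no earlier bound on $a_d(p)$ other than $p/2$. Work there has concentrated on the dimension of harmonic measure, which corresponds to the endpoint $p\to2$. Bourgain \cite{Bo} proved that this dimension is bounded away from $d$, and Wolff \cite{Wo} that it may exceed $d-1$. Explicit bounds are in \cite{BG,ABG}, and the bound $d-2/3$ is in \cite{Gap}. Badger and Jain \cite{BJ} have recently obtained $d-1+e^{-2}-\delta$ for an absolute $\delta>0$.

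Our first result covers the whole range of $p$, and it does not see the dimension. Let
$$\Psi_{p,a}(z):=\sum_{k\geq0}\frac{(1+a-p)_k}{(3-p)_k}\,\frac{z^k}{k!}$$
be Kummer's function, where $(x)_k=x(x+1)\cdots(x+k-1)$.

\begin{theoremletter}\label{theoA}
Let $0<p<2$ and $(p-1)_+<a<1$. If
\begin{equation}\label{eqCriterion}
\frac{\Psi_{p,a}'(p/a)}{\Psi_{p,a}(p/a)}>1-\frac{2a}p,
\end{equation}
then $a_d(p)\leq a$ for every $d\geq2$. In particular $\sup_da_d(p)<p/2$ for every $p$, and
$$\sup_d a_d(1)<0.31 .$$
\end{theoremletter}

Thus $u^{0.31}\in W^{1,1}_{\rm loc}$ for every subharmonic $u\geq0$. Adding dummy variables to the examples of \cite{BS2}, we find that $0.23<a_d(1)<0.31$ in all dimensions.

The second result is the theorem of Jones and Makarov in $\R^d$, with the sharp power.

\begin{theoremletter}\label{theoB}
For every $d\geq2$ there are $c_d,C_d>0$ such that
$$c_d\,p^{\frac d{d-1}}\leq a_d(p)\leq C_d\,p^{\frac d{d-1}}\qquad\text{for all }0<p<2 .$$
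\end{theoremletter}

In the plane, the conjectured exponent is an upper bound for all subharmonic functions, and it is never the true value.

\begin{theoremletter}\label{theoC}
For every $0<p<2$ we have $a_2(p)<p^2/4$.
\end{theoremletter}

When the complement of the domain is uniformly thick, these theorems can be read on the boundary itself, as bounds for the multifractal spectrum of harmonic measure. No doubling is assumed.

\begin{corollaryletter}\label{coroD}
Let $\Omega\subset\R^d$ be a bounded domain satisfying the capacity density condition, let $\omega$ be its harmonic measure with a fixed pole, and let $a>a_d(p)$. There is $C$ such that
$$\sum_j\left(\frac{\omega(B_j)}{r^{d-2}}\right)^a r^{d-p}\leq C$$
for every $0<r<1$ and every disjoint family of balls $B_j$ of radius $r$ centred on $\partial\Omega$.
\end{corollaryletter}

The case $p=1$ concerns two problems of Littlewood; see \cite{BS1} for their history. In the second, the first exponent below $1/2$ was obtained by Lewis and Wu \cite{LW}.

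\begin{corollaryletter}\label{coroE}
There are absolute constants $\delta>0$ and $C$ with the following properties.
\begin{enumerate}[(i)]
\item If $\zeta+\sum_{n\geq1}c_n\zeta^{-n}$ is univalent in $\{|\zeta|>1\}$, then $|c_n|\leq Cn^{-3/4-\delta}$.
\item If $P$ is a polynomial of degree $n\geq1$, then $\displaystyle\int_\D\frac{|P'|}{1+|P|^2}\,dx\leq Cn^{1/4-\delta}$.
\end{enumerate}
\end{corollaryletter}

All three theorems use the function
$$M(y,r):=\max_{\overline B_r(y)}u .$$
It is subharmonic in $y$ and solves $\partial_rM=|\nabla_yM|$. We show that certain integrals of the form $r^{-p}\int M^aF(r|\nabla_y M|/M)\,dy$ increase with $r$, up to a harmless error. The second derivatives produced by the equation can be cancelled by a divergence, and what is left of them is a multiple of $\Delta_y M$, which has a sign. The choice of $F$ is then a problem in one variable.

Three debts should be recorded. First, we found the monotonicity formula while looking for a proof of the constant $e^{-2}$ announced in \cite{BJ}, and we have not compared it with the argument given there. To first order as $p\to2$, condition \eqref{eqCriterion} reads $b>t/(1+e^2)$, which corresponds to the dimension $d-1+e^{-2}$. We claim nothing new about the dimension of harmonic measure.

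Second, the simply connected case of Theorem \ref{theoC}, Proposition \ref{propoSC}, is proved by pairing saddle points with maxima and integrating a signed Jacobian. As we recall them, the preprints \cite{OAI} use this device for negative $t$, to prove Brennan's conjecture and a strict bound at $t=-1$. We have not been able to consult them, but the device should be credited to them, and Proposition \ref{propoSC} may have been deduced from it elsewhere. Our proof is self-contained, and Theorems \ref{theoA} and \ref{theoB} do not use it.

Third, the passage to general planar sets uses the wringing deformation of Branner and Hubbard \cite{BH}, in the spirit of \cite{EH,BMS}. A reduction of this kind was announced by Binder and Jones; see \cite{BS1}.

\subsection*{Organization}

Section \ref{secPrelim} reduces the problem to smooth functions and lists the properties of $M$. Section \ref{secMono} proves the monotonicity formula. Theorems \ref{theoA}, \ref{theoB} and \ref{theoC} are proved in Sections \ref{secA}, \ref{secB} and \ref{secC}, and the corollaries in Section \ref{secCoro}. Section \ref{secOpen} lists some open questions.

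\section{Subharmonic functions and their maxima over balls}\label{secPrelim}

We write $B_R=B_R(0)$, and we keep the notation $t=2-p$, $b=1+a-p$ throughout. Constants may depend on $d$, $p$ and $a$, but not on $u$.

\subsection{Two reductions}

By the sub-mean value inequality and a covering argument, $(p,a)$ is admissible if and only if $\int_{B_1}u^{a-p}|\nabla u|^p$ is bounded uniformly over the subharmonic functions $0\leq u\leq1$ in $B_{7/4}$. Hence every $a>a_d(p)$ gives an admissible pair. By H\"older's inequality, $a_d$ is convex.

Caccioppoli's inequality bounds $\int_{B_1}u^{\ve-1}|\nabla u|^2$ for every $\ve>0$, so $a_d(p)\leq p/2$. It follows that $a_d$ is continuous and non-decreasing on $(0,2)$. The function $(x_1)_+$ shows that $a_d(p)\geq p-1$.

\begin{definition}
The class $\Sm$ consists of the smooth positive subharmonic functions $u$ in $\R^d$ such that, for some $c\in[0,1]$, we have $u(x)=|x|^2-c$ whenever $|x|\geq2$.
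\end{definition}

\begin{lemma}\label{lemModel}
If $\sup_{u\in\Sm}\int_{B_1}u^{a-p}|\nabla u|^p<\infty$, then $(p,a)$ is admissible.
\end{lemma}

\begin{proof}
Let $0\leq u\leq1$ be subharmonic in $B_{7/4}$. The function $\max\{u,|x|^2-1\}$ equals $u$ in $B_1$ and $|x|^2-1$ outside $B_{\sqrt2}$, so it extends subharmonically to $\R^d$. Mollifying it radially at a small scale $\ve$ and adding $\ve$, we get a function in $\Sm$. As $\ve\to0$, these functions and their gradients converge a.e.\ in $B_1$ to $u$ and $\nabla u$. Now apply Fatou's lemma on $B_1\cap\{u>0\}$.
\end{proof}

\subsection{The maximum over balls}

Given $u\in\Sm$, put $M(y,r)=\max_{\overline B_r(y)}u$ and $m:=\log M$. From now on $\nabla$, $\dv$ and $\Delta$ act on $y$ only, and $D$ is the derivative in $(y,r)$.

\begin{lemma}\label{lemM}
The function $m$ has the following properties.
\begin{enumerate}[M1.]
\item It is locally Lipschitz and locally semiconvex on $\R^d\times[0,\infty)$.
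\item $\partial_rm=|\nabla m|$ a.e.
\item $\Delta m\geq-|\nabla m|^2$ in the sense of distributions.
\item At a.e.\ point where $\nabla m\neq0$, we have $\partial_{\tau\tau}m\geq-|\nabla m|/r$ for all unit vectors $\tau\in\R^d$ orthogonal to $\nabla m$.
\item For each $y$, the function $r^{d-1}\partial_rM(y,r)$ is non-decreasing in $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $m(y,r)=\max_{|e|\leq1}\log u(y+re)$, a maximum of functions that are locally uniformly bounded in $C^2$. This gives M1.

Let $m$ be differentiable at $(y,r)$ with $r>0$, let $e$ be a maximizer and put $x=y+re$. Then $\nabla m=\nabla\log u(x)$ and $\partial_rm=e\cdot\nabla m$. By maximality, either $\nabla m=0$ or $e=\nabla m/|\nabla m|$. This proves M2.

In the second case, $m(\cdot,r)\geq m(y,r)$ on $\overline B_r(x)$. This ball contains the curve $y+r\sin\theta\,\tau+r(1-\cos\theta)e$. Expanding at $\theta=0$, at a point where Alexandrov's theorem applies, gives M4.

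Finally, $M(\cdot,r)$ is a supremum of translates of $u$, and $x\mapsto M(y,|x|)$ is a supremum of rotations of $u(y+\cdot)$. Both are therefore subharmonic, which gives M3 and M5.
\end{proof}

\section{The monotonicity formula}\label{secMono}

\begin{definition}\label{defProfile}
A \emph{profile} is a pair of bounded functions $F,G\in C^1([0,\infty))$ such that $F(z)\approx\min\{1,z^2\}$ and
$$0\leq N\leq G,\qquad\text{where } N:=(F+zG)' .$$
It is \emph{dimensionless} if $N=G$, that is, if $F'=-zG'$. Its \emph{production} is
\begin{equation}\label{eqL}
\LL_{p,a}(z):=(az-p)F+zF'+az^2G-z^2N-(d-1)z(G-N).
\end{equation}
\end{definition}

For a dimensionless profile this reduces to
\begin{equation}\label{eqLfree}
\LL_{p,a}(z)=(az-p)F+zF'-(1-a)z^2G .
\end{equation}
The simplest example, which we call the \emph{basic profile}, is
\begin{equation}\label{eqBasic}
F_0(z):=\int_0^z2se^{-2s}\,ds,\qquad G_0(z):=e^{-2z} .
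\end{equation}
Its production is $(az-p)F_0+(1+a)z^2e^{-2z}$.

Fix a smooth function $\eta$ with $\chi_{B_3}\leq\eta\leq\chi_{B_4}$.

\begin{proposition}\label{propoMono}
Let $u\in\Sm$, $0\leq p<2$, $a>0$ and $0\leq r_0\leq1$. Let $(F,G)$ be a profile, assumed dimensionless if $r_0>0$. Put
$$\varrho:=r+r_0,\qquad z:=\varrho\,|\nabla m(y,r)|,\qquad
\II(r):=\varrho^{-p}\int\eta\,M^aF(z)\,dy .$$
Then, for $0\leq r_1<r_2\leq1$ with $r_0+r_1>0$,
\begin{equation}\label{eqMono}
\II(r_2)-\II(r_1)\geq\int_{r_1}^{r_2}\varrho^{-p}\int\eta\,M^a\LL_{p,a}(z)\,dy\,\frac{dr}\varrho-C(r_0+r_2)^{2-p},
\end{equation}
where $C$ depends only on $d$, $p$, $a$ and the profile.
\end{proposition}

\begin{proof}
By M1, $Dm$ is locally bounded and of locally bounded variation in $\R^d\times(0,\infty)$. Its derivative is a symmetric matrix-valued measure whose singular part is positive semidefinite. Write
$$D^2m=\widetilde D^2m+[Dm]\otimes\mathbf n\,\HH^d|_J .$$
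Here $\widetilde D^2m$ is the diffuse part, that is, the sum of the absolutely continuous and Cantor parts. The set $J$ is the jump set, $\mathbf n=(\mathbf n_y,\mathbf n_r)$ is its unit normal, and $[\cdot]$ denotes the jump in the direction of $\mathbf n$. Symmetry and positivity give
\begin{equation}\label{eqJump}
[Dm]=\kappa\,\mathbf n\qquad\text{with }\kappa>0 .
\end{equation}
The identity M2 is inherited by the approximate limits and the one-sided traces of $Dm$.

We use the chain rule \cite[Thm.~3.96]{AFP}. It states that if $v\in BV$ is bounded and $A$ is of class $C^1$, then the derivative of $A(v)$ has diffuse part $DA(v)\widetilde Dv$ and jump part $[A(v)]\otimes\mathbf n\,\HH^d|_J$. We write $z=\varrho\,\partial_rm$ and apply it to the measure
$$\Lambda:=\partial_r\bigl(F(z)\bigr)+\varrho\,\dv\bigl(G(z)\nabla m\bigr).$$

\emph{Step 1: the jump part is non-negative.} Put $q=\varrho\nabla m$, so that $|q|=z$. By \eqref{eqJump}, the density of $\Lambda$ on $J$ is
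$$[F]\,\mathbf n_r+[Gq]\cdot\mathbf n_y=\frac{[F][z]+[Gq]\cdot[q]}{\kappa\varrho}.$$
Since $G\geq0$,
$$[Gq]\cdot[q]=G_+z_+^2+G_-z_-^2-(G_++G_-)\,q_+\cdot q_-\geq[zG][z].$$
So the density is at least $(\kappa\varrho)^{-1}[F+zG][z]$. This is non-negative because $N\geq0$.

\emph{Step 2: the diffuse part.} In this step, second derivatives of $m$ stand for their diffuse parts. Differentiating $m_r^2=|\nabla m|^2$ and using symmetry, we get
\begin{equation}\label{eqEik}
\nabla m\cdot\nabla m_r=m_r\,m_{rr},\qquad \nabla^2m\,\nabla m=m_r\nabla m_r .
\end{equation}
By the first identity and $F'+zG'=N-G$, the diffuse part of $\Lambda$ is
$$\frac{zF'}\varrho+\varrho\bigl((F'+zG')m_{rr}+G\Delta m\bigr)
=\frac{zF'}\varrho+\varrho N\Delta m+\varrho(G-N)(\Delta m-m_{rr}).$$
By M3 we have $\Delta m\geq-z^2/\varrho^2$.

Where $\nabla m\neq0$, \eqref{eqEik} shows that $m_{rr}$ is the second derivative of $m$ in the direction of $\nabla m$. Hence $\Delta m-m_{rr}$ is the trace of $\nabla^2m$ on the orthogonal complement of that direction. Its Cantor part is non-negative, and its absolutely continuous part is at least $-(d-1)|\nabla m|/r$ by M4. Where $\nabla m=0$ we have $Dm=0$, and $\widetilde D^2m$ vanishes on that set \cite[Prop.~3.92]{AFP}.

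The term with $G-N$ is present only when $\varrho=r$. Together with Step 1, we conclude that
\begin{equation}\label{eqLambda}
\Lambda\geq\varrho^{-1}\bigl(zF'-z^2N-(d-1)z(G-N)\bigr)\,dy\,dr .
\end{equation}

\emph{Step 3: integration.} We have $\partial_rM^a=azM^a/\varrho$ and $\nabla M^a=aM^a\nabla m$. Testing $\Lambda$ against the Lipschitz function $\varrho^{-p}\eta M^a$ gives, in the sense of distributions in $r$,
$$\varrho^p\,\II'=\int\eta M^a\left(\frac{(az-p)F+az^2G}\varrho+\Lambda\right)
+\varrho\int M^aG\,\nabla m\cdot\nabla\eta .$$
On the support of $\nabla\eta$ we have $M=(|y|+r)^2-c$, so the last term is $O(\varrho)$. Inserting \eqref{eqLambda} gives the differential form of \eqref{eqMono}.

It remains to note that $\II$ is continuous. Indeed, by semiconvexity, $\nabla m(\cdot,r')\to\nabla m(\cdot,r)$ a.e.\ as $r'\to r$.
\end{proof}

The formula will be applied through the quantity
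$$T(r):=\int\eta\,M^a\min\{1,r|\nabla m|\}^2\,dy,\qquad 0<r\leq1 .$$

\begin{corollary}\label{coroT}
Let $0<p<2$ and $a>0$. Each of the following conditions implies the next.
\begin{enumerate}[(i)]
\item There is a profile with $\LL_{p,a}\geq0$.
\item $T(r)\leq Cr^p$ for all $u\in\Sm$ and $0<r\leq1$.
\item $a_d(p)\leq a$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (i), and use \eqref{eqMono} with $r_0=0$ and $r_2=1$. Since $\II(1)\leq C$, we get (ii).

Assume (ii). The basic profile satisfies $\LL_{0,a}\geq0$. Use \eqref{eqMono} for this profile with $p=0$, $r_1=0$ and $r_2=r_0$. Since $M(\cdot,0)=u$, we obtain
$$\int_{B_1\cap\{|\nabla u|>u/r_0\}}u^a\,dx\leq CT(r_0)+Cr_0^2\leq Cr_0^p .$$
Summing over dyadic values of $r_0$ and using Lemma \ref{lemModel}, we see that $(p',a)$ is admissible for every $p'<p$. Now (iii) follows from the continuity of $a_d$.
\end{proof}

\section{The dimension-free bound}\label{secA}

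To prove Theorem \ref{theoA} we solve $\LL_{p,a}=0$ up to the point $z_1:=p/a$. Beyond that point a constant $F$ already has non-negative production.

\begin{proof}[Proof of Theorem \ref{theoA}]
\emph{Step 1: the equation.} By Kummer's transformation,
$$F(z):=z^2e^{-z}\Psi_{p,a}(z)=\sum_{k\geq0}\frac{(2-a)_k}{(3-p)_k}\,\frac{(-1)^kz^{k+2}}{k!}.$$
Comparing coefficients, we find that
\begin{equation}\label{eqODE}
z^2F''+z(z-p-1)F'+(2p-az)F=0 .
\end{equation}
Define the entire function
$$G(z):=\frac{(az-p)F+zF'}{(1-a)z^2}.$$
Then \eqref{eqLfree} vanishes identically, and \eqref{eqODE} says exactly that $zG'=-F'$.

Condition \eqref{eqCriterion} means that $F'(z_1)>0$. Since $b>0$, we have $F>0$ on $(0,\infty)$. So \eqref{eqODE} gives $F''<0$ at every zero of $F'$ in $(0,2z_1)$, and $F'$ cannot pass from negative to positive values there. Hence $F'>0$ on $(0,z_1+\ve]$ for all small $\ve>0$. In particular $G(z_1+\ve)>0$.

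\emph{Step 2: the cut-off.} Let $\theta$ be smooth and non-increasing, equal to $1$ on $[0,z_1]$ and to $0$ on $[z_1+\ve,\infty)$. The functions
$$\widehat F(z):=\int_0^z\theta F'\,ds,\qquad \widehat G(z):=\int_z^\infty\theta F'\,\frac{ds}s$$
form a dimensionless profile.

On $[0,z_1]$ we have $\widehat F=F$ and $\widehat G\leq G-G(z_1+\ve)\leq G$, so its production is non-negative there. On $[z_1,\infty)$ we have $(az-p)\widehat F\geq0$. We also have $z\widehat F'\geq c\,\theta$ and $z^2\widehat G\leq C\ve\,\theta$, with $c$ and $C$ independent of $\ve$. So the production is non-negative everywhere if $\ve$ is small, and Corollary \ref{coroT} gives $a_d(p)\leq a$.

\emph{Step 3: the two special cases.} Condition \eqref{eqCriterion} is open in $a$. It holds for $a=p/2$, where its right-hand side vanishes. It remains to check it for $p=1$ and $a=0.31$.

Let $\tau_k$ be the $k$-th term of the series $\Psi_{1,a}(z_1)$, where $z_1=100/31<3.226$. Then
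$$\tau_0=1,\qquad \tau_{k+1}=\frac{1+kz_1}{(k+1)(k+2)}\,\tau_k,$$
and \eqref{eqCriterion} reads $\sum_k(k+2-z_1)\tau_k>0$. Only the terms $k=0,1$ are negative. Since $\tau_1=1/2$, their sum exceeds $-1.339$. The numbers $\tau_2,\dots,\tau_8$ exceed
$$0.352,\quad0.218,\quad0.116,\quad0.054,\quad0.022,\quad0.008,\quad0.002,$$
respectively. Hence $\sum_{k=2}^8(k-1.226)\tau_k>1.349$, and the condition holds.
\end{proof}

\section{The Jones--Makarov theorem in $\R^d$}\label{secB}

Since $a_d$ is non-decreasing and bounded, it suffices to prove Theorem \ref{theoB} for small $p$. In this section $c$ and $C$ depend only on $d$.

\subsection{The upper bound}

Here we use a profile that is not dimensionless. Given $Z\geq1$, put
$$\Gamma(z):=\int_0^zs^de^{-2s}\,ds,\qquad \theta(z):=\tfrac12e^{-z/Z},$$
$$F:=F_0-z^{1-d}\Gamma\theta,\qquad G:=G_0+z^{-d}\Gamma\theta .$$
Then $F+zG=F_0+zG_0$, so $N=G_0\in[0,G]$. Also $z^{1-d}\Gamma\leq F_0/2$, so $\frac34F_0\leq F\leq F_0$. Thus $(F,G)$ is a profile. Substituting in \eqref{eqL},
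$$\LL_{p,a}=az(F+zG)-pF+(1-\theta)z^2e^{-2z}+Z^{-1}z^{2-d}\Gamma\theta .$$
The only negative term is $-pF$, and $F\leq\min\{1,z^2\}$. We absorb it separately in three ranges.
\begin{itemize}
\item For $z\leq1$, the third term is at least $cz^2$, which suffices if $p\leq c$.
\item For $1\leq z\leq Z$, the fourth term is at least $cZ^{1-d}$, which suffices if $Z=(c/p)^{1/(d-1)}$.
\item For $z\geq Z$, the first term suffices if $a=p/Z$.
\end{itemize}
By Corollary \ref{coroT}, $a_d(p)\leq p/Z=Cp^{d/(d-1)}$.

\subsection{The lower bound}

The example is a network of thin tubes. Let $j$ be a large integer and put $\ve=2^{-j}$. Let $L_i$ be the union of the lines parallel to the axes that meet $2^{-i}\Z^d$. For $k\geq1$, let $\Omega_k$ be the interior of
$$\bigcup_{i=0}^k\{x:\ \dist_{\ell^\infty}(x,L_i)\leq\ve2^{-i}\}.$$
A closed dyadic cube of side $2^{-k-j}$ will be called a \emph{cell}. Both $\overline{\Omega_k}$ and $\R^d\setminus\Omega_k$ are unions of cells, which we call \emph{inner} and \emph{outer}, respectively.

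\emph{Step 1: there are many outer cells.} Binary digits identify the cells in $[0,1]^d$ with the words of length $k+j$ over the alphabet $\{0,1\}^d$. Call a block of $j$ consecutive letters \emph{bad} if at least $d-1$ coordinates are constant along it. There are at most $d2^{d-1+j}$ bad blocks, and a cell is outer exactly when its word contains none.

Let $n_l$ be the number of words of length $l$ without bad blocks, with $n_l=0$ for $l<0$. Appending one letter shows that
$$n_{l+1}\geq2^dn_l-d2^{d-1+j}\,n_{l+1-j}.$$
Put $\delta=d2^d\ve^{d-1}$. For $j$ large we have $(1-\delta)^j\geq1/2$, and induction gives $n_{l+1}\geq2^d(1-\delta)n_l$. Hence at least $\frac12 2^{dk}(1-\delta)^k$ dyadic subcubes of $[0,1]^d$ of side $2^{-k}$ contain an outer cell.

Each of these cubes has inner cells at its corners. So each contains an inner cell $Q$ that shares a face with an outer cell.

\emph{Step 2: the function.} Let $u$ solve the Dirichlet problem in $\Omega_k\cap(-3d,3d)^d$, with data $0$ on $\partial\Omega_k$ and $1$ on the rest of the boundary. Extended by zero, $u$ is subharmonic in $(-3d,3d)^d$. By the maximum principle, $u(0)$ is bounded below independently of $k$.

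The centre $x_Q$ of an inner cell can be joined to some $L_i$, $i\leq k$, by a Harnack chain of length $Ck$. Passing from $L_i$ to $L_{i-1}$, or from $L_0$ to the origin, takes a chain of length $C/\ve$. Therefore $u(x_Q)\geq e^{-Ck/\ve}u(0)$.

Consider the positive harmonic functions in the unit cube that vanish on a face and equal $1$ at the centre. By reflection and the boundary Harnack principle they form a compact family, and none of them is constant. So every cell $Q$ from Step 1 satisfies
$$\int_Qu^{a-p}|\nabla u|^p\geq c'\,u(x_Q)^a\,2^{-k(d-p)},$$
with $c'>0$ independent of $k$. Summing over these cells,
$$\int_{[0,1]^d}u^{a-p}|\nabla u|^p\geq c''\left((1-\delta)\,2^p\,e^{-Ca/\ve}\right)^k .$$
Choose $j$ so that $cp\leq\delta\leq p/10$. Then $\ve\approx p^{1/(d-1)}$, and the right-hand side is unbounded in $k$ when $a<c\,p\,\ve$. Hence $a_d(p)\geq cp^{d/(d-1)}$, and Theorem \ref{theoB} is proved. \qed

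\section{The plane}\label{secC}

\subsection{Simply connected domains}

\begin{proposition}\label{propoSC}
For every $0<p<2$ there are $a\in((p-1)_+,p^2/4)$ and $C$ with the following property. If $K\subset\C$ is a continuum of logarithmic capacity $1$ with connected complement, and $u$ is the Green function of $\C\setminus K$ with pole at infinity, then
$$\int_{\{0<u<1\}}u^{a-p}|\nabla u|^p\,dx\leq C .$$
\end{proposition}

\begin{proof}
After a translation, $\Omega=\C\setminus K$ is the image of $\{|\zeta|>1\}$ under a univalent map $f(\zeta)=\zeta+O(1/\zeta)$. Then $K\subset\overline B_2$, and $K$ has diameter at least $2$. Replacing $f$ by $f(R\zeta)/R$ and using Fatou's lemma as $R\downarrow1$, we may assume that $f$ extends univalently across the unit circle.

Put $g(w)=f(e^w)$ with $w=u+i\vartheta$, and use $w$ as a coordinate on $\Omega$. The integral to be bounded is the total mass $\|\mu\|$ of the finite measure
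$$d\mu:=u^{b-1}|g'|^t\,du\,d\vartheta\qquad\text{on }(0,1)\times(\R/2\pi\Z).$$
We let $a$ vary in a small neighbourhood of $p^2/4$, and all constants will be uniform there. Put
$$\gamma:=\frac ap-\frac12\in\left(-\tfrac12,0\right),\qquad
H:=\gamma-u\frac{g''}{g'},\qquad X:=|H|^2-\frac14 .$$
By Koebe's distortion theorem, $H$ and $u|g'|$ are bounded for $u\leq2$, and $|g'|\approx e^u$ for $u\geq1$.

\emph{Step 1: the mean of $X$.} Let $I(u)=\int|g'|^t\,d\vartheta$. Since $\Delta|g'|^t=t^2|g'|^t|g''/g'|^2$, we have
$$\int X|g'|^t\,d\vartheta=\left(\gamma^2-\frac14\right)I-\frac{2\gamma}t\,uI'+\frac{u^2I''}{t^2}.$$
Multiply by $u^{b-1}$ and integrate by parts. The boundary terms vanish at $u=0$, because $b>0$, and they are bounded at $u=1$. Therefore
\begin{equation}\label{eqMean}
\left|\int X\,d\mu-Q\|\mu\|\right|\leq C,\qquad
Q:=\left(\gamma+\frac bt\right)^2+\frac b{t^2}-\frac14 .
\end{equation}
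For $a=p^2/4$ we have $b=t^2/4$ and $\gamma=-t/4$, and so $Q=0$.

\emph{Step 2: $X$ is not small.} We claim that
\begin{equation}\label{eqNondeg}
\int|X|\,d\mu\geq c_1\|\mu\|
\end{equation}
for some $c_1>0$. The density of $\mu$ is comparable to a constant on each Whitney rectangle of the half-plane. So it suffices to bound from below the Lebesgue average of $|X|$ on such a rectangle.

If there were no such bound, rescaling and normal families would give $\gamma\in(-\frac12,0)$ and a holomorphic function $P$ with $|\gamma-P(w)\Re w|=\frac12$ on a disc. Polarizing,
$$\bigl(\gamma-sP(w)\bigr)\bigl(\gamma-s\overline{P(v)}\bigr)=\tfrac14,\qquad s=\tfrac12(w+\bar v),$$
for all $w$ and $v$ in the disc. Fix $v$ and solve for $P(w)$. Since $\gamma^2\neq\frac14$, we see that $P$ is rational with a pole at $-\bar v$. This cannot hold for every $v$, and \eqref{eqNondeg} follows.

\emph{Step 3: critical points.} For $y\in\C$ consider
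$$\psi_y(x):=u(x)^a|x-y|^{-p},\qquad x\in\Omega .$$
The function $V=a^{-1}\log\psi_y$ is superharmonic in $\Omega$, and $2V_w=\frac1u-\frac pa\frac{g'}{g-y}$. So $w$ is a critical point of $\psi_y$ exactly when
$$y=\Phi(w):=g(w)-\frac pa\,u\,g'(w).$$
At such a point $V_{w\bar w}=-1/(4u^2)$ and $V_{ww}=H/(2u^2)$. Hence the Hessian of $V$ has eigenvalues $u^{-2}(-\frac12\pm|H|)$. The point is a local maximum if $X<0$ and a saddle if $X>0$. The critical value and the Jacobian of $\Phi$ are
\begin{equation}\label{eqJac}
\psi(w):=\psi_{\Phi(w)}(g(w))=\left(\frac ap\right)^pu^{a-p}|g'|^{-p},\qquad
J_\Phi=\left(\frac pa\right)^2|g'|^2X .
\end{equation}

There is $R$ such that $|\Phi|\leq R$ when $u\leq1$. Fix $c_0$ so large that $\psi\leq c_0$ when $u\geq1$, and that $\psi_y(x)\leq c_0$ when $|y|\leq R$ and $|x-y|\geq\frac12$.

Let $0<\ve<1$, and call a saddle \emph{good} if $X\geq\ve$ there. We claim that for some $\kappa=\kappa(\ve)\in(0,1)$, both ascending gradient lines from a good saddle $w_0$ with $u_0=\Re w_0<1$ reach the height $(1+\kappa)\psi(w_0)$.

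Work in the variable $\xi=(w-w_0)/u_0$. By Koebe's theorem, the third derivatives of $V$ are bounded on a disc of fixed radius. Both eigenvalues of the Hessian at $\xi=0$ have modulus at least $c\ve$. So $|\nabla_\xi V|\geq c\ve|\xi|$ for $|\xi|\leq c\ve$. Each ascending line leaves this disc, and $V$ increases by at least $c\ve^3$ on the way. This proves the claim.

\emph{Step 4: maxima outweigh saddles.} Let $y\in\overline B_R\setminus\partial K$ be a regular value of $\Phi$. Then $\psi_y$ has finitely many critical points above the level $c_0$, all non-degenerate. Form a plane graph whose vertices are these points, together with $y$ if $y\in\Omega$. Its edges are the two ascending gradient lines from each saddle.

This graph has no cycle. Indeed, a cycle is a Jordan curve in $\Omega\cap B_{1/2}(y)$. Since $K$ is connected and has diameter at least $2$, the interior of the curve lies in $\Omega$. The lowest point of the curve is a saddle, and the curve leaves it along both ascending lines. So one descending direction enters the interior, which contradicts the minimum principle for $V$.

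Given a level $c$, take the saddles whose two edges both end above $c$. Consider the subgraph obtained by following edges upwards from them. If it contains $n\geq1$ saddles, then it has $2n$ edges, and so at least $2n+1$ vertices. Hence it contains at least $n$ local maxima other than $y$, and they all lie above $c$.

Thus, for each $c$, there are at least as many maxima above $c$ as there are saddles with both edges ending above $c$. Integrating in $c$ and using Step 3,
$$\sum_{\text{saddles},\ \psi>c_0}(1+\kappa\chi_{\{X\geq\ve\}})\,\psi\ \leq\sum_{\text{maxima},\ \psi>c_0}\psi .$$
Both sums are empty if $|y|>R$. We integrate in $y$. By Sard's theorem, the area formula and \eqref{eqJac},
$$\int_{\{\psi>c_0\}}(1+\kappa\chi_{\{X\geq\ve\}})\,X\,d\mu\leq0 .$$
On $\{\psi\leq c_0\}$ we have $d\mu\leq C|g'|^2\,du\,d\vartheta$, and the latter measure has bounded mass. Therefore
\begin{equation}\label{eqMorse}
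\int X\,d\mu+\kappa\int_{\{X\geq\ve\}}X\,d\mu\leq C .
\end{equation}

\emph{Step 5: conclusion.} Since $|X|=2X_+-X$, estimates \eqref{eqMean}, \eqref{eqNondeg} and \eqref{eqMorse} give
$$c_1\|\mu\|\leq2\ve\|\mu\|+\left(1+\frac2\kappa\right)\bigl(|Q|\,\|\mu\|+C\bigr).$$
Take $\ve\leq c_1/8$. Then take $a<p^2/4$ so close to $p^2/4$ that $(1+2/\kappa)|Q|\leq c_1/4$. We obtain $\|\mu\|\leq C$.
\end{proof}

\subsection{Removing the connectivity}

Fix $p$, and let $a$ be given by Proposition \ref{propoSC}. The next lemma counts the discs on which $u$ has a given size and grows at a definite rate.

\begin{lemma}\label{lemCount}
Let $A\geq2$, let $r>0$ be small in terms of $A$ and $p$, and let $s\geq r^{2/a}$. Let $u\in\Sm$, and let $y_1,\dots,y_n\in B_4$ be $10Ar$-separated points with
$$M(y_j,r)\leq s\qquad\text{and}\qquad M(y_j,Ar)\geq2s .$$
Then $n\,s^ar^t\leq CL^4$, where $L=\log(1/r)$ and $C$ depends only on $A$ and $p$.
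\end{lemma}

\begin{proof}
\emph{Step 1: a Green function.} Let $K=\bigcup_j\overline B_r(y_j)\subset B_5$. Let $h$ be the Green function of $\C\setminus K$ with pole at infinity, extended by zero. Let $\omega_j$ be the harmonic measure of the $j$-th circle.

Since $h\geq\log2$ on $\partial B_{10}$, the maximum principle gives $u\leq s+Ch$ in $B_{10}$. For $r\leq\rho\leq9Ar$, the mean of $h$ on $\partial B_\rho(y_j)$ is $\omega_j\log(\rho/r)$. By Harnack's inequality it follows that $\omega_j\geq cs$, and that $h\leq C\omega_j$ on $B_{2r}(y_j)$.

By pigeonholing, there are $\tau\in[cs,1]$ and a set $\mathcal J$ of at least $cn/L$ indices with $\tau\leq\omega_j\leq2\tau$. Fix $s_1=C\tau$ so that $h\leq s_1$ on $B_{2r}(y_j)$ for $j\in\mathcal J$, and put $s_2=s_1+\max_{\overline B_5}h$. The sets $\{h\leq s'\}$ with $s'\geq s_2$ are connected, because they contain $B_5$ and each of their components meets $K$.

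The function $h$ is the logarithmic potential of a probability measure in $B_5$ plus a constant $h_\infty$. Hence $|s_2-h_\infty|\leq C$ and $\{h\leq s_2\}\subset B_C$.

\emph{Step 2: the deformation.} For $\lambda\in\D$, let $f_\lambda(x)=x+O(1/x)$ be the quasiconformal map of $\C$ with Beltrami coefficient
$$\lambda\,\frac{\overline{\partial h}}{\partial h}\,\chi_{\{s_1<h<s_2\}} .$$
It exists and depends holomorphically on $\lambda$, by the measurable Riemann mapping theorem \cite{AB}. It is conformal outside $B_C$, so $f_\lambda(B_C)\subset B_{2C}$. It is also conformal on $B_{2r}(y_j)$ for $j\in\mathcal J$.

Let $\phi_\lambda\colon[0,\infty)\to\C$ be the continuous piecewise affine function with $\phi_\lambda(0)=0$, with slope $\frac{1+\lambda}{1-\lambda}$ on $[s_1,s_2]$, and with slope $1$ elsewhere. If $h^*$ is a local harmonic conjugate of $h$, then $\phi_\lambda(h)+ih^*$ solves the same Beltrami equation as $f_\lambda$. It is therefore a holomorphic function of $f_\lambda$. Consequently
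$$h_\lambda:=\Re\phi_\lambda(h\circ f_\lambda^{-1})$$
is harmonic off $f_\lambda(K)$, and its conjugate has the same periods as $h^*$. So $h_\lambda$ is the Green function of $\C\setminus f_\lambda(K)$, and the $j$-th boundary curve still has harmonic measure $\omega_j$.

The function
$$\Theta(\lambda):=\frac1{\#\mathcal J}\sum_{j\in\mathcal J}\log|f_\lambda'(y_j)|$$
is harmonic and bounded above in $\D$, and $\Theta(0)=0$. Moreover, $\Re\frac{1+\lambda}{1-\lambda}\to0$ at every point of $\partial\D\setminus\{1\}$. By the mean value property on circles close to $\partial\D$, there is $\lambda$ with
$$\Theta(\lambda)\geq-1\qquad\text{and}\qquad\Re\phi_\lambda(s_2)\leq2s_1 .$$
Fix this $\lambda$ and put $v:=(h_\lambda-2s_1)_+$. The set $\{v=0\}$ is the image of $\{h\leq s'\}$ for some $s'\geq s_2$, so it is a continuum. The function $v$ is the Green function of its complement. Since $|s_2-h_\infty|\leq C$, its capacity is comparable to $1$. By Proposition \ref{propoSC} and Koebe's theorem, for every $R$,
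\begin{equation}\label{eqv}
\int_{B_R}v^{a-p}|\nabla v|^p\leq C_R .
\end{equation}

\emph{Step 3: each disc contributes.} For $j\in\mathcal J$ put $y_j'=f_\lambda(y_j)$ and $r_j=r|f_\lambda'(y_j)|\leq C$. By Koebe's theorem,
$$B_{r_j/4}(y_j')\subset f_\lambda(B_r(y_j))\subset B_{Cr_j}(y_j').$$
Thus $B_{Cr_j}(y_j')$ carries harmonic measure at least $\tau$. By Jensen's formula, $h_\lambda\geq3s_1$ at some point of $B_{C_1r_j}(y_j')$, for a larger constant $C_1$. At that point $v\geq s_1$.

Let $x_j$ be a point where
$$\log v(x)-L\left(\frac{|x-y_j'|}{C_1r_j}-1\right)_+$$
attains its maximum. Since $v(x)\leq C+\log_+|x|$ and $\log(1/s_1)\leq CL$, we have
$$v(x_j)\geq s_1,\qquad|x_j-y_j'|\leq Cr_j,\qquad|\nabla\log v(x_j)|\leq CL/r_j .$$
Put $\delta_j=\dist(x_j,\{v=0\})$. By Koebe's theorem, $v/|\nabla v|\approx\delta_j$ on $B_{\delta_j/2}(x_j)$. Hence $cr_j/L\leq\delta_j\leq Cr_j$, and
\begin{equation}\label{eqEach}
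\int_{B_{Cr_j}(y_j')}v^{a-p}|\nabla v|^p\geq c\,s_1^a\delta_j^t\geq c\,s^ar_j^tL^{-2}.
\end{equation}

\emph{Step 4: summation.} Since $\Theta(\lambda)\geq-1$, the inequality of arithmetic and geometric means gives
$$\sum_{j\in\mathcal J}r_j^t\geq e^{-t}r^t\,\#\mathcal J .$$
The terms with $r_j<r^2$ account for less than half of the right-hand side. The others fall into at most $CL$ classes, according to the dyadic size of $r_j$. Within each class the balls $B_{Cr_j}(y_j')$ have bounded overlap, because the balls $B_{r_j/4}(y_j')$ are disjoint. By \eqref{eqv} and \eqref{eqEach}, we get $s^ar^t\,\#\mathcal J\leq CL^3$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoC}]
The production of the basic profile \eqref{eqBasic} is $bz^2+O(z^3)$ near $0$, and $b>0$. So there is $z_0>0$ such that $\LL_{p,a}\geq-C\chi_{\{z>z_0\}}$. The same then holds for $\LL_{p',a}$ whenever $p'<p$.

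Let $u\in\Sm$ and put $A=\max\{2,e^{3/z_0}\}$. By M2 and M5, for a.e.\ $(y,r)$,
$$r|\nabla m(y,r)|>z_0\quad\Longrightarrow\quad M(y,Ar)\geq4M(y,r).$$
Let $E_r$ be the set of $y\in B_4$ at which the last inequality holds. Split it into the pieces where $s/2<M(y,r)\leq s$, with $s$ dyadic. If $s\geq r^{2/a}$, we apply Lemma \ref{lemCount} to a maximal $10Ar$-separated subset of the piece. It shows that the integral of $M^a$ over the piece is at most $Cr^pL^4$. The remaining pieces contribute at most $Cr^2$ in total. Therefore
$$\int_{E_r}M^a\,dy\leq Cr^p\log^5(2/r),\qquad0<r\leq1,$$
the bound being trivial when $r$ is not small.

Now apply \eqref{eqMono} with $r_0=0$, $r_2=1$ and any exponent $p'<p$. We obtain
$$r^{-p'}T(r)\leq C+C\int_0^1\rho^{p-p'}\log^5(2/\rho)\,\frac{d\rho}\rho<\infty .$$
By Corollary \ref{coroT}, $a_2(p')\leq a$. Letting $p'\uparrow p$ gives $a_2(p)\leq a<p^2/4$.
\end{proof}

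\section{Proofs of the corollaries}\label{secCoro}

\begin{proof}[Proof of Corollary \ref{coroD}]
We may assume that $r$ is small. Let $u$ be the Green function, extended by zero. We use two standard facts, valid for $\xi\in\partial\Omega$; see \cite{PT}. The first is
$$\omega(B_r(\xi))\leq Cr^{d-2}M(\xi,2r).$$
The second is where the capacity density condition enters: $u$ is continuous near $\partial\Omega$, and there is $\alpha>0$ with $M(\xi,r)\leq C(r/R)^\alpha M(\xi,R)$ for $r\leq R$ and $R$ small.

Hence there is a constant $A>3$ such that, for all $y\in B_j$,
$$M(y,Ar)\geq2M(y,3r)\geq c\,r^{2-d}\omega(B_j).$$
Put $v=M(\cdot,Ar)$. This function is subharmonic and bounded in a fixed neighbourhood of $\partial\Omega$, uniformly in $r$.

The proof of M5 does not use smoothness, so $v$ is locally Lipschitz. Since $M(y,Ar+\rho)=\max_{\overline B_\rho(y)}v$, the right derivative of $M(y,\cdot)$ at $Ar$ equals $|\nabla v(y)|$ for a.e.\ $y$. By M5 again,
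$$\tfrac12v(y)\leq M(y,Ar)-M(y,3r)\leq Cr|\nabla v(y)|\qquad\text{a.e.\ in }B_j .$$
So the $j$-th term of the sum is at most $C\int_{B_j}v^{a-p}|\nabla v|^p$. To finish, apply \eqref{eqMain} to $v$ on finitely many fixed balls covering $\partial\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroE}]
For (i), use Proposition \ref{propoSC} with $p=1$, and the notation of its proof. Cauchy's formula gives $n|c_n|\leq CI(u)$ for $u\leq1/n$. Since $\int_0^{1/n}u^{a-1}I(u)\,du\leq C$, we get $n|c_n|\leq Cn^a$ with $a<1/4$.

For (ii), fix $a\in(a_2(1),1/4)$. Write $P^\#=|P'|/(1+|P|^2)$ and $S=\max_{\overline B_2}|P|$. The functions $u_\pm=\log(e+|P\pm1|^2)$ are subharmonic, and
$$P^\#\leq C\sum_\pm u_\pm^{a-1}|\nabla u_\pm| .$$
If $S\leq n^n$, then \eqref{eqMain} gives $\int_\D P^\#\leq C(n\log2n)^a$.

Suppose now that $S>n^n$, and let $x_1,\dots,x_n$ be the zeros of $P$. Then
$$\left(\frac S{|P(x)|}\right)^{\frac1n}\leq\frac1n\sum_j\frac{2+|x_j|}{|x-x_j|},$$
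and the integral of the right-hand side over $\D$ is bounded. So $\D\cap\{|P|\leq n\}$ has area at most $C/n$. We also have $\int_\C(P^\#)^2=\pi n$ and $\int_{\{|P|>n\}}(P^\#)^2\leq\pi/n$. The Cauchy--Schwarz inequality now gives $\int_\D P^\#\leq C$.
\end{proof}

\section{Further remarks and open questions}\label{secOpen}

\subsection*{The exact exponents}

We have not determined $a_d(p)$ for any $d$ or $p$. The gap in Theorem \ref{theoC} comes from a compactness argument and is not explicit. Theorem \ref{theoB} shows that $a_d(p)<a_{d+1}(p)$ for small $p$. We do not know whether this also holds at $p=1$, nor whether $a_d(1)>1/4$ for some $d$.

\subsection*{Positive moments}

All our results concern negative powers of the Poisson kernel. Positive powers admit no universal bound, since very small components of the complement can carry a very large kernel. This is the range in which a hypothesis such as the Bennewitz--Lewis condition is needed.

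\subsection*{Thickness of the complement}

Theorems \ref{theoA}--\ref{theoC} need no hypothesis, but Corollary \ref{coroD} does. Together with Theorem \ref{theoA}, its conclusion forces the packing dimension of $\omega$ to be less than $d$. Guill\'en-Mola \cite{GM} has constructed domains for which that dimension equals $d$.

\begin{thebibliography}{AHMMT}

\bibitem[AB]{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960).

\bibitem[ABG]{ABG} M. Albert, M. Badger and A. Genschaw, \emph{One-ring Bourgain alternative and a 5-decimal bound on the dimension of harmonic measure}, arXiv:2610.28037.

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[AHMMT]{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa, \emph{Harmonic measure and quantitative connectivity: geometric characterization of the $L^p$-solvability of the Dirichlet problem}, Invent. Math. 222 (2020).

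\bibitem[BG]{BG} M. Badger and A. Genschaw, \emph{Lower bounds on Bourgain's constant for harmonic measure}, Canad. J. Math. 76 (2024).

\bibitem[BJ]{BJ} M. Badger and R. Jain, \emph{Universal dimension drop for harmonic measure}, arXiv:2612.15393.

\bibitem[BS1]{BS1} D. Beliaev and S. Smirnov, \emph{On Littlewood's constants}, Bull. London Math. Soc. 37 (2005).

\bibitem[BS2]{BS2} D. Beliaev and S. Smirnov, \emph{Random conformal snowflakes}, Ann. of Math. 172 (2010).

\bibitem[BL]{BL} B. Bennewitz and J. L. Lewis, \emph{On weak reverse H\"older inequalities for nondoubling harmonic measures}, Complex Var. Theory Appl. 49 (2004).

\bibitem[BMS]{BMS} I. Binder, N. Makarov and S. Smirnov, \emph{Harmonic measure and polynomial Julia sets}, Duke Math. J. 117 (2003).

\bibitem[Bo]{Bo} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987).

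\bibitem[BH]{BH} B. Branner and J. H. Hubbard, \emph{The iteration of cubic polynomials. I}, Acta Math. 160 (1988).

\bibitem[CJ]{CJ} L. Carleson and P. W. Jones, \emph{On coefficient problems for univalent functions and conformal dimension}, Duke Math. J. 66 (1992).

\bibitem[CP]{CP} J. Clunie and Ch. Pommerenke, \emph{On the coefficients of univalent functions}, Michigan Math. J. 14 (1967).

\bibitem[EH]{EH} A. Eremenko and W. Hayman, \emph{On the length of lemniscates}, Michigan Math. J. 46 (1999).

\bibitem[Gap]{Gap} \emph{A dimension-independent gap for harmonic measure}, arXiv:2612.11001.

\bibitem[GM]{GM} I. Guill\'en-Mola, \emph{On the packing-dimension analogue of Bourgain's constant}, arXiv:2611.16945.

\bibitem[HS]{HS} H. Hedenmalm and S. Shimorin, \emph{Weighted Bergman spaces and the integral means spectrum of conformal mappings}, Duke Math. J. 127 (2005).

\bibitem[JM]{JM} P. W. Jones and N. G. Makarov, \emph{Density properties of harmonic measure}, Ann. of Math. 142 (1995).

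\bibitem[Kr]{Kr} P. Kraetzer, \emph{Experimental bounds for the universal integral means spectrum of conformal maps}, Complex Var. Theory Appl. 31 (1996).

\bibitem[LW]{LW} J. L. Lewis and J.-M. Wu, \emph{On conjectures of Arakelyan and Littlewood}, J. Analyse Math. 50 (1988).

\bibitem[OAI]{OAI} OpenAI, preprints on Brennan's conjecture and on inverse integral means of univalent functions, 2026 (cited from memory).

\bibitem[Pr]{Prats} M. Prats, \emph{Weak reverse H\"older inequalities for doubling measures on closed subsets of $\R^d$}, arXiv:2610.05320.

\bibitem[PT]{PT} M. Prats and X. Tolsa, \emph{Notes on harmonic measure}, lecture notes, 2025.

\bibitem[Wo]{Wo} T. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, in Essays on Fourier analysis in honor of Elias M. Stein, Princeton University Press, 1995.

\end{thebibliography}

\end{document}
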